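\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\epf}{\hfill$\Box$\medskip}

\title{A Prophet Inequality for Optimal Switching\\ with Exponentially Many Modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finite horizon optimal switching for a plant with $N$ on/off units, hence $2^N$ modes. The payoff rates are general adapted processes, supermodular in the set of running units. We prove that the best adapted strategy loses, relative to a plant that switches for free, at most $1+\varepsilon$ times as much as a prophet whose switching costs are multiplied by $O(\varepsilon^{-1}\log^7N)$. This holds for every horizon and every filtration, provided the start-up costs differ by factors polynomial in $N$. For submodular payoffs a factor of order $N$ is necessary. The proof combines a perturbation inequality for the Lov\'asz extension with an explicit Bellman function. The same tools give an $O(\log^7N)$-competitive online algorithm for minimizing nonnegative submodular functions with switching costs, where convex function chasing gives a ratio of order $N$.
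\end{abstract}

\noindent{\bf AMS Classification subjects}: 93E20; 60G40; 68W27; 90C27.

\medskip
\noindent{\bf Keywords}: optimal switching; prophet inequality; perfect foresight; submodular function; Bellman function; competitive ratio.

\section{Introduction}

Since Brennan and Schwartz (1985), optimal switching has been a standard way to value a facility whose operating mode can be changed at a cost. Djehiche, Hamad\`ene and Popier (2009) solved the finite horizon problem with $q$ modes for data adapted to a Brownian filtration. They characterized the value by $q$ interconnected Snell envelopes and derived an optimal strategy from them. Hamad\`ene and Zhang (2010) and Hu and Tang (2010) developed the corresponding theory of reflected backward SDEs, and Carmona and Ludkovski (2008) proposed a Monte Carlo method.

The example that motivates Djehiche, Hamad\`ene and Popier is a power plant whose modes are sets of running turbines. With $N$ distinct units there are $q=2^N$ modes, and a system with one equation per mode soon becomes too large to write down. A common substitute is the perfect foresight value: one simulates the payoffs, schedules the units with hindsight, and averages. This is the simplest of the information relaxations of Brown, Smith and Sun (2010), and it overestimates the true value. Results that limit such an overestimate are known in optimal stopping as prophet inequalities, after Krengel and Sucheston (1978). We look for one that remains informative when the number of modes is exponential.

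Let $\psi_t(S)$ be the payoff rate when the set $S$ of units is running, and let $\ell(u)$ be the total switching cost of a schedule $u$. We compare
$$
Y_0=\sup_{u\ \rm adapted}E\Big[\int_0^T\psi_t(u_t)dt-\ell(u)\Big],\qquad
\Pi(\alpha)=E\Big[\sup_{u}\Big(\int_0^T\psi_t(u_t)dt-\alpha\,\ell(u)\Big)\Big],
$$
and the value $\bar Y=E\int_0^T\max_S\psi_t(S)dt$ of a plant that switches for free. Thus $\bar Y-Y_0$ is the loss that switching costs cause to the manager. Likewise $\bar Y-\Pi(\alpha)$ is the loss of a prophet who pays $\alpha$ times as much for each switch.

We assume that the units are complements, in the sense that $\psi_t$ is supermodular (see Topkis (1998)). An example is
$$
\psi_t(S)=\sum_{i\in S}\pi_i(t)+\sum_A\lambda_A(t)\ind_{\{A\subset S\}}-\sum_A\mu_A(t)\ind_{\{A\cap S\ne\emptyset\}},\qquad \lambda_A,\mu_A\ge0.
$$
Here each unit has its own margin, a production line earns money only when all its units run, and a shared service is paid for as soon as one of its users runs. All the coefficients may be random.

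Bounds of the type we seek can be read from the theory of online algorithms. For arbitrary running costs, the $O(\log^2q)$ bound of Bubeck, Cohen, Lee and Lee (2019) for metrical task systems gives a factor of order $N^2$. Under complementarity the problem has a convex extension, and the theorem of Sellke (2020) on chasing convex functions gives a factor of order $N$. We know of no better bound. Two related results concern different problems: Hazan and Kale (2012) bound the regret of online submodular minimization against a fixed set, and Buchbinder, Naor and Wajc (2025) treat submodular maximization with recourse.

We replace the factor $N$ by a power of $\log N$. Our main result is
\begin{equation}\label{intro}
\bar Y-\Pi(1)\le \bar Y-Y_0\le(1+\varepsilon)\big(\bar Y-\Pi(\alpha)\big),\qquad \alpha=\frac{C}{\varepsilon}\log^7n.
\end{equation}
The constant $C$ is absolute. The number $n$ is, up to a constant factor, the sum of the start-up costs divided by the smallest of them, so it is of order $N$ when these costs are comparable. No Markov property, independence or regularity in time is needed. Complementarity is needed: when the units are substitutes, $\alpha$ may have to be of order $N$.

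To prove (\ref{intro}) we let the manager follow the conditional law $p$ of the prophet's current mode. The vector $m$ of the marginals of $p$ has the right running cost, but its variation cannot be controlled by that of the prophet. The manager must therefore lag behind $m$, and two questions arise.

The first is which errors are harmless. Let $D_{ij}$ be the conditional probability that exactly one of the units $i,j$ is on. We show that every error with a small Lipschitz constant for $D$ is harmless, for all submodular running costs at once. Hence only pairwise probabilities are needed, however many units interact. The second question is how to keep the error Lipschitz while $m$ and $D$ both fluctuate. We do so with a Bellman function that is concave in $p$ and has a polylogarithmic Lipschitz constant.

Several ideas come from earlier work. Following the conditional law of a hindsight optimum is the method of Kesselheim, Molinaro, Patton and Singla (2026) and of OpenAI (2026). The latter also uses concave potentials to separate the arrival of information from the motion of the optimum. Cosson and Massouli\'e (2024) move only when a potential pays for the move, and Coester and Lee (2019) give separate guarantees for running and switching costs. The random splicing in Lemma \ref{splice} adapts an argument of Razborov (1992) on submodular complexity measures. Our kernels are the soft matrix scalings of Chizat, Peyr\'e, Schmitzer and Vialard (2018), used as Lipschitz partitions of unity in the spirit of Lee and Naor (2005).

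Section 2 contains the model, the main theorem and a rounding procedure. Section 3 reduces the theorem to the existence of a Bellman function. The perturbation inequality is proved in Section 4 and the Bellman function is built in Section 5. Section 6 gives a strategy that does not use the law of the payoffs. Section 7 contains lower bounds.

\section{The problem and preliminary results}

Let $\cJ$ be the family of subsets of $V=\{1,\dots,N\}$ and let $S_0\in\cJ$ be the initial mode. Starting unit $i$ costs $a_i$ and stopping it costs $b_i$, so that
$$
\ell(S,S')=\sum_{i\in S'\setminus S}a_i+\sum_{i\in S\setminus S'}b_i .
$$
A {\it schedule} is a right-continuous function $u:[0,T)\to\cJ$ with finitely many jumps. We put $u_{0-}=S_0$ and $\ell(u)=\sum_t\ell(u_{t-},u_t)$. A {\it strategy} is an adapted random schedule. The numbers $Y_0$, $\Pi(\alpha)$ and $\bar Y$ are defined as in the introduction.

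A function $f$ on $\cJ$ is {\it submodular} if $f(S\cup S')+f(S\cap S')\le f(S)+f(S')$ for all $S,S'$, and {\it supermodular} if $-f$ is submodular. The letter $C$ denotes absolute constants, and $x\lesssim y$ means $x\le Cy$.

\subsection{Assumptions and main result}

The filtered space $(\Omega,\cF,(\cF_t)_{t\le T},P)$ is arbitrary. We assume:
\begin{itemize}
\item[(i)] Each $\psi(S)$ is progressively measurable and $E\int_0^T|\psi_t(S)|dt<\infty$.
\item[(ii)] The function $S\mapsto\psi_t(\omega,S)$ is supermodular for every $(t,\omega)$.
\item[(iii)] The costs are constants with $a_i>0$ and $0\le b_i\le a_i$, and $b_i=a_i$ for $i\in S_0$.
\end{itemize}
We choose the unit of money so that $\min_ia_i=1$, and set
$$
n=2+\sum_{i\in V}\lceil a_i\rceil .
$$

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for $0<\varepsilon\le1$ and $\alpha\ge C\varepsilon^{-1}\log^7n$,
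$$
\bar Y-Y_0\le(1+\varepsilon)\big(\bar Y-\Pi(\alpha)\big).
$$
In particular, $\bar Y-\Pi(1)\le\bar Y-Y_0\lesssim(\log n)^7\,\big(\bar Y-\Pi(1)\big)$.
\end{theorem}

Put $d(S,S')=\sum_{i\in S\triangle S'}a_i$. A unit that is initially off is started at least as often as it is stopped. Hence every sequence of modes that begins at $S_0$ satisfies
\begin{equation}\label{sym}
\frac12\sum_kd(S_{k-1},S_k)\le\sum_k\ell(S_{k-1},S_k)\le\sum_kd(S_{k-1},S_k).
\end{equation}

\subsection{The Lov\'asz extension}

Let $I$ consist of $\lceil a_i\rceil$ copies of each unit $i$ and two further indices $\bot,\top$. Then $|I|=n$. We identify a mode $S$ with the vector $x\in\{0,1\}^I$ that equals $1$ exactly on $\top$ and on the copies of the units of $S$. We write $x_0$ for $S_0$. With this identification,
\begin{equation}\label{code}
\|x-x'\|_1\le2d(x,x'),\qquad x,x'\in\cJ.
\end{equation}

Let $\cP$ be the set of probability measures on $\cJ$. For $p\in\cP$, write $\la p,f\ra=\sum_xp(x)f(x)$ and
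$$
m_i=m_i(p)=p(x_i=1),\qquad D_{ij}=D_{ij}(p)=p(x_i\ne x_j),\qquad i,j\in I.
$$
Both are linear in $p$. Moreover $D$ is a pseudometric bounded by $1$, and $m_i=D_{i\bot}$. We let $\dist(p,\tilde p)$ be the minimum of $E\|X-\tilde X\|_1$ over the couplings $(X,\tilde X)$ of $p$ and $\tilde p$.

For each unit $i$ choose one of its copies $c(i)$ uniformly at random. For $y\in\R^I$ put $S_\theta(y)=\{i\in V:y_{c(i)}>\theta\}$. Given $f:\cJ\to\R$, define
$$
\hat f(y)=E_c\int_{-R}^Rf(S_\theta(y))d\theta-(R+y_\bot)f(V)-(R-y_\top)f(\emptyset),
$$
which is the same for all $R\ge\|y\|_\infty$. Let $\cK$ be the convex cone $\{y:y_\bot\le y_i\le y_\top\mbox{ for all }i\}$.

\begin{proposition}\label{lovasz}
Let $f$ be submodular. Then:
\begin{itemize}
\item[(i)] $\hat f$ is convex and positively homogeneous.
\item[(ii)] $\hat f(y\vee y')+\hat f(y\wedge y')\le\hat f(y)+\hat f(y')$.
\item[(iii)] $\hat f=f$ on $\cJ$, and adding a constant vector to $y$ does not change $\hat f(y)$.
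\item[(iv)] For $y\in\cK$, $\hat f(y)=E_c\int_{y_\bot}^{y_\top}f(S_\theta(y))d\theta$.
\end{itemize}
\end{proposition}

\pf By Lov\'asz (1983), the function $z\mapsto\int_{-R}^Rf(\{z>\theta\})d\theta-Rf(V)-Rf(\emptyset)$, with $R\ge\|z\|_\infty$, is convex and positively homogeneous on $\R^N$. This gives (i). The level sets of $y\vee y'$ and $y\wedge y'$ are the unions and intersections of those of $y$ and $y'$, which gives (ii). The rest follows from the definition. \epf

\subsection{Rounding}

Until the proof of Theorem \ref{main} is completed, we fix $0<\varepsilon\le1/4$ and put $\kappa=\varepsilon/(2n)$.

\begin{definition}
A vector $y\in\R^I$ is {\rm safe} for $p\in\cP$ if $\|y-m(p)\|_\infty\le\varepsilon/2$ and there is $y^\circ\in\cK$ with $\|y-y^\circ\|_\infty\le\kappa$ such that
$$
\hat f(y^\circ)\le(1+\varepsilon)\la p,f\ra\quad\mbox{for every submodular } f\ge0 .
$$
\end{definition}

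The error $\kappa$ cannot be ignored, because $f$ may be arbitrarily large outside the support of $p$. We remove it by merging nearby coordinates before choosing a level set.

\begin{proposition}\label{round}
There is a random Borel map $Z:\R^I\to\cJ$ such that:
\begin{itemize}
\item[(i)] $Z(x)=x$ for $x\in\cJ$.
\item[(ii)] $E\,d(Z(y),Z(\tilde y))\le2\|y-\tilde y\|_1$ for all $y,\tilde y$.
\item[(iii)] If $y$ is safe for $p$, then $Ef(Z(y))\le(1+6\varepsilon)\la p,f\ra$ for every submodular $f\ge0$.
\end{itemize}
\end{proposition}

\pf Let $z=z(y)$ minimize $\frac12\|z-y\|_2^2+\kappa\sum_{\{i,j\}}|z_i-z_j|$. Take $\theta$ uniform on $(\varepsilon,1-\varepsilon)$, independent of $c$, and put $Z(y)=S_\theta(z(y))$. The optimality condition for $z$ is
\begin{equation}\label{prox}
y_i-z_i=\kappa\sum_{j}\xi_{ij},
\end{equation}
where $\xi$ is antisymmetric, $|\xi_{ij}|\le1$, and $\xi_{ij}=1$ when $z_i>z_j$. Hence $\|z-y\|_\infty\le\varepsilon/2$, which gives (i).

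Let $\tilde z,\tilde\xi$ correspond to $\tilde y$, and let $t_i$ be the sign of $z_i-\tilde z_i$. By (\ref{prox}),
$$
\|z-\tilde z\|_1=\sum_it_i(y_i-\tilde y_i)-\kappa\sum_{\{i,j\}}(t_i-t_j)(\xi_{ij}-\tilde\xi_{ij}).
$$
If $t_i>t_j$, then $z_i-z_j>\tilde z_i-\tilde z_j$ and so $\xi_{ij}\ge\tilde\xi_{ij}$. Therefore $\|z-\tilde z\|_1\le\|y-\tilde y\|_1$. A given copy of unit $i$ is chosen with probability at most $1/a_i$, and $\theta$ has density at most $2$. This proves (ii).

Suppose now that $y$ is safe. If $z_i>z_j$, then $\xi_{il}\ge\xi_{jl}$ for $l\notin\{i,j\}$, and $\xi_{ij}-\xi_{ji}=2$. By (\ref{prox}), $z_i-z_j\le y_i-y_j-2\kappa$. It follows that
$$
z_i-z_j\le(y^\circ_i-y^\circ_j)^+\qquad\mbox{for all }i,j.
$$
Thus $z$ is obtained from $y^\circ$ by shortening the gaps between consecutive values and adding a constant. So $z\in\cK$, and $\hat f(z)\le\hat f(y^\circ)$ by Proposition \ref{lovasz}(iv). Since $\|z-m\|_\infty\le\varepsilon$, the range of $\theta$ lies in $[z_\bot,z_\top]$. Consequently
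$$
Ef(Z(y))\le\frac{\hat f(z)}{1-2\varepsilon}\le\frac{1+\varepsilon}{1-2\varepsilon}\la p,f\ra\le(1+6\varepsilon)\la p,f\ra .
$$
\epf

\section{A verification theorem}

In the next statement, $y$ is the manager's position before rounding and $p$ is the conditional law of the prophet's mode. The map $\Gamma$ gives the manager's next position, and the decrease of $B$ pays for the move.

\begin{theorem}\label{verif}
Let $A>0$. Suppose that the continuous maps $B:\R^I\times\cP\to\R$ and $\Gamma:\R^I\times\cP\to\R^I$ satisfy, for all $y,p,\tilde p$:
\begin{itemize}
\item[(B1)] $B(y,\cdot)$ is concave and $|B(y,p)-B(y,\tilde p)|\le A\dist(p,\tilde p)$.
\item[(B2)] $\Gamma(y,p)$ is safe for $p$, and $B(y,p)=\|y-\Gamma(y,p)\|_1+B(\Gamma(y,p),p)$.
\item[(B3)] $B(y,p)\ge B(m(p),p)$.
\end{itemize}
Then $\bar Y-Y_0\le(1+6\varepsilon)\big(\bar Y-\Pi(16A)\big)$.
\end{theorem}

\pf {\bf Step 1}. {\it Discrete time.} Let $(\cG_k)_{0\le k\le K}$ be a filtration. Let $f_k\ge0$ be integrable, $\cG_k$-measurable random submodular functions. Let $X_0=x_0$ and let $X_1,\dots,X_K$ be arbitrary random modes, not necessarily adapted. Denote by $p_k$ the law of $X_k$ given $\cG_k$, and define the bounded adapted sequence
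$$
y_0=x_0,\qquad y_k=\Gamma(y_{k-1},p_k).
$$
The law of $(X_{k-1},X_k)$ given $\cG_{k-1}$ is a coupling of $p_{k-1}$ and $E[p_k|\cG_{k-1}]$. So (B1) and Jensen's inequality yield
$$
EB(y_{k-1},p_k)\le EB(y_{k-1},p_{k-1})+A\,E\|X_k-X_{k-1}\|_1 .
$$
By (B2), the left side equals $E\|y_k-y_{k-1}\|_1+EB(y_k,p_k)$. By (B1) and (B3),
$$
EB(y_K,p_K)\ge EB(y_K,p_0)-A\,E\|X_K-x_0\|_1\ge B(y_0,p_0)-A\,E\|X_K-x_0\|_1 .
$$
Summing over $k$, we obtain
$$
E\sum_k\|y_k-y_{k-1}\|_1\le2A\,E\sum_k\|X_k-X_{k-1}\|_1 .
$$
Put $Z_k=Z(y_k)$, with $Z$ independent of everything else. We have $\la p_k,f_k\ra=E[f_k(X_k)|\cG_k]$. Proposition \ref{round}, (\ref{sym}) and (\ref{code}) now give
\begin{equation}\label{discrete}
E\sum_k\big(f_k(Z_k)+\ell(Z_{k-1},Z_k)\big)\le E\sum_k\big((1+6\varepsilon)f_k(X_k)+16A\,\ell(X_{k-1},X_k)\big).
\end{equation}
By Fubini's theorem, (\ref{discrete}) also holds for some fixed realization of the map $Z$. For this realization $(Z_k)$ is adapted.

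\medskip\noindent
{\bf Step 2}. {\it Continuous time.} The function $\varphi_t(S)=\max_{S'}\psi_t(S')-\psi_t(S)$ is nonnegative and submodular. Let $K$ be a power of $2$ and put $t_k=(k-1)T/K$. Take $\cG_0$ trivial and, for $1\le k\le K$,
$$
\cG_k=\cF_{t_k},\qquad f_k(S)=E\Big[\int_{t_k}^{t_{k+1}}\varphi_t(S)dt\,\Big|\,\cG_k\Big].
$$
The error
$$
e_K=\sum_{S,k}E\Big|f_k(S)-\int_{t_k}^{t_{k+1}}\varphi_t(S)dt\Big|
$$
tends to $0$. Indeed, as a function of $\varphi$ it is a seminorm bounded by twice the $L^1(dt\otimes dP)$ norm. It vanishes for large $K$ when $\varphi$ is an adapted step process with dyadic jump times, and such processes are dense among integrable progressive processes.

For each $\omega$, let $(X_k)$ minimize $(1+6\varepsilon)\int_0^T\varphi_t(u_t)dt+16A\,\ell(u)$ over the finitely many schedules that are constant on the intervals $[t_k,t_{k+1})$, ties being broken in a fixed order. Call the minimum $\mu_K$. The schedule equal to $Z_k$ on $[t_k,t_{k+1})$ is a strategy, so (\ref{discrete}) gives
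$$
\bar Y-Y_0\le E\mu_K+4e_K .
$$
The jump times of any schedule can be approximated by dyadic ones. Hence $\mu_K$ decreases to the infimum over all schedules. It is dominated by its value at the constant schedule $S_0$. Letting $K\to\infty$,
$$
\bar Y-Y_0\le E\inf_u\Big((1+6\varepsilon)\int_0^T\varphi_t(u_t)dt+16A\,\ell(u)\Big)\le(1+6\varepsilon)\big(\bar Y-\Pi(16A)\big).
$$
\epf

\section{A perturbation inequality for submodular functions}

Convexity of $\hat f$ shows that $m(p)$ is safe for $p$. We now find many other safe vectors. Given modes $x^1,\dots,x^k$, say that $i,j\in I$ are in the same {\it atom} if $x^l_i=x^l_j$ for all $l$. There may be $2^k$ atoms. The next lemma allows each of them to be moved separately, at a price that does not depend on their number.

\begin{lemma}\label{splice}
Let $f$ be submodular, let $x^1,\dots,x^k\in\cJ$ and put $s=x^1+\dots+x^k$. If $h\in\R^I$ is constant on atoms and $\|h\|_\infty\le1/4$, then $s\pm h\in\cK$ and
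\begin{equation}\label{spl}
\hat f(s+h)+\hat f(s-h)\le2\sum_{l=1}^kf(x^l).
\end{equation}
In particular, if $f\ge0$ then $\hat f(s+h)\le2\sum_lf(x^l)$.
\end{lemma}

\pf Put $s^l=x^1+\dots+x^l$. Let $\xi^l$ be a random vector that takes independent uniform values in $\{0,1\}$ on the atoms of $x^1,\dots,x^l$. We claim that
\begin{equation}\label{ind}
E\hat f(s^l+\xi^l)\le f(x^1)+\dots+f(x^l).
\end{equation}
For $l=0$ the vector $\xi^0$ is constant and both sides vanish. Assume (\ref{ind}) for $l$. Write $x=x^{l+1}$ and take independent copies $\xi,\tilde\xi$ of $\xi^l$. With coordinatewise products, both
$$
\zeta=(1-x)\xi+x\tilde\xi\qquad\mbox{and}\qquad\tilde\zeta=(1-x)\tilde\xi+x\xi
$$
have the law of $\xi^{l+1}$. Checking the cases $x_i=0$ and $x_i=1$, we find
$$
(\xi+2x)\wedge(\tilde\xi+1)=x+\zeta,\qquad(\xi+2x)\vee(\tilde\xi+1)=x+\tilde\zeta+1 .
$$
Add $s^l$ to these vectors and apply Proposition \ref{lovasz}:
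\begin{align*}
\hat f(s^{l+1}+\zeta)+\hat f(s^{l+1}+\tilde\zeta)&\le\hat f(s^l+\xi+2x)+\hat f(s^l+\tilde\xi)\\
&\le\hat f(s^l+\xi)+\hat f(s^l+\tilde\xi)+2f(x).
\end{align*}
Taking expectations proves (\ref{ind}) for $l+1$.

Let $O$ be a union of atoms of $x^1,\dots,x^k$. Let $\xi=\xi^k$, and let $\bar\xi$ equal $1-\xi$ on $O$ and $\xi$ elsewhere. Then $\bar\xi$ has the law of $\xi$, and
$$
E[\xi\vee\bar\xi]=\tfrac12+\tfrac12\ind_O,\qquad E[\xi\wedge\bar\xi]=\tfrac12-\tfrac12\ind_O .
$$
Jensen's inequality, Proposition \ref{lovasz}(ii) and (\ref{ind}) give (\ref{spl}) with $\frac12\ind_O$ in place of $h$. In general $h+\frac14$ is a convex combination of vectors $\frac12\ind_O$, and (\ref{spl}) follows.

Finally, an index outside the atom of $\bot$ has $s_i\ge s_\bot+1$, and an index outside the atom of $\top$ has $s_i\le s_\top-1$. Hence $s\pm h\in\cK$, and $\hat f(s-h)\ge0$ when $f\ge0$. \epf

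We fix the parameters
\begin{equation}\label{param}
L=\lceil\log_2n\rceil,\quad\eta=2^{-L},\quad\Lambda=10L,\quad\beta=\frac{\varepsilon}{8\Lambda(L+1)},\quad\delta=\frac{\beta}{8(L+1)} .
\end{equation}
Note that $L+1\le n$, $\ \frac1{2n}\le\eta\le\frac1n$, $\ e^{-\Lambda}\le n^{-14}$ and $\delta\le1/L$.

\begin{proposition}\label{safe}
Let $p\in\cP$. Suppose that $|v_i-v_j|\le\beta D_{ij}$ for all $i,j$, that $\|v\|_\infty\le\beta$, and that $\|w\|_\infty\le\beta\eta$. Then $y=m+v+w$ is safe for $p$.
\end{proposition}

\pf Clearly $\|y-m\|_\infty\le\varepsilon/2$. Let $X^1,X^2,\dots$ be independent with law $p$. For $0\le s\le L$, obtain $v^s$ by averaging $v$ over each atom of $X^1,\dots,X^{2^s}$. Let $v^{-1}$ be the constant vector equal to the average of $v$.

Let $\Omega_0$ be the event that, for every $0\le s\le L$, all these atoms have $D$-diameter at most $\Lambda2^{-s}$. Two indices are in the same atom with probability $(1-D_{ij})^{2^s}$. Hence
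$$
P(\Omega_0^c)\le(L+1)n^2e^{-\Lambda}\le1/n .
$$
On $\Omega_0$ we have $\|v-v^s\|_\infty\le\beta\Lambda2^{-s}$ for $-1\le s\le L$. The vector $h^s=\ind_{\Omega_0}(v^s-v^{s-1})$ is constant on the atoms of the first $2^s$ samples. On $\Omega_0$ it is an average of $v-v^{s-1}$, so $\|h^s\|_\infty\le2\beta\Lambda2^{-s}$.

Put $\gamma=8\beta\Lambda=\varepsilon/(L+1)$. Apply Lemma \ref{splice} to these samples with $h=2^sh^s/\gamma$, divide by $2^s$, and take expectations. We find that $y^s=m+\gamma^{-1}Eh^s$ lies in $\cK$, and that $\hat f(y^s)\le2\la p,f\ra$ for every submodular $f\ge0$. Define
$$
y^\circ=v^{-1}+(1-\varepsilon)m+\gamma\sum_{s=0}^Ly^s=m+v^{-1}+E\big[\ind_{\Omega_0}(v^L-v^{-1})\big].
$$
The first expression shows that $y^\circ\in\cK$ and $\hat f(y^\circ)\le(1-\varepsilon+2\varepsilon)\la p,f\ra$. The second gives
$$
\|y-y^\circ\|_\infty\le\beta\eta+\beta\Lambda\eta+\beta P(\Omega_0^c)\le3\beta\Lambda/n\le\kappa .
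$$
\epf

\section{Existence of the Bellman function}

We shall build a positive definite matrix $G(p)$ such that $m+\delta Gg$ is safe whenever $\|g\|_\infty\le1$. The function $B$ will be the sum of two terms. One measures $y-m$ by means of $G^{-1}$. The other is a function of $p$ that cancels the convexity of the first.

Throughout this section, $\rho$ and $r$ range over the $L+1$ scales $1,\frac12,\dots,\eta$. We fix a segment $t\mapsto(1-t)p^0+tp^1$ in $\cP$, and a prime denotes the derivative in $t$. All estimates hold at every point of the segment. We have $m''=0$ and $D''=0$. Take an optimal coupling $(X,\tilde X)$ of the endpoints and put $\tau_i=P(X_i\ne\tilde X_i)$. Then
\begin{equation}\label{tau}
|m_i'|\le\tau_i,\qquad|D_{ij}'|\le\tau_i+\tau_j,\qquad\tau:=\sum_i\tau_i=\dist(p^0,p^1).
\end{equation}

\subsection{Averaging kernels}

We need a Markov kernel at each scale whose column sums are bounded, so that no single index has much influence. Define
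$$
F_r=\min_{\phi\in\R^I}\Big(\frac12\sum_{i,j}e^{\phi_i+\phi_j-D_{ij}/r}+L\sum_ie^{-\phi_i/L}\Big).
$$
The objective is coercive and has a positive definite Hessian. Its minimizer $\phi$ is therefore unique and is a smooth function of the symmetric matrix $D$. Put $\lambda_{ij}=\phi_i+\phi_j-D_{ij}/r$ and $K_{ij}=e^{\lambda_{ij}}$. The first order condition is
\begin{equation}\label{foc}
s_i:=\sum_jK_{ij}=e^{-\phi_i/L}.
\end{equation}
We set
$$
P_r(i,j)=\frac{K_{ij}}{s_i},\qquad J_r=\frac12\sum_{i,j}K_{ij}(\lambda_{ij}')^2+\frac1L\sum_is_i(\phi_i')^2,\qquad J=\sum_rrJ_r ,
$$
and, for $\rho\le r$,
$$
W_{\rho,r}(i,k,j)=P_\rho(i,k)P_r(i,j).
$$

\begin{lemma}\label{kernel}
The following estimates hold.
\begin{itemize}
\item[(i)] $P_r(i,j)\le e^{-D_{ij}/r}$, $\ \sum_iP_r(i,j)\le e$, and $P_r(k,j)\le e^{2D_{ik}/r}P_r(i,j)$.
\item[(ii)] $|F_r'|\lesssim\tau/r$, $\ F_r''=J_r$, and $\max_{i,j}(D_{ij}')^2\lesssim n^2J$.
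\item[(iii)] For $W=W_{\rho,r}$, with sums over all triples,
$$
\sum|W'|\lesssim\frac{L\tau}{\rho},\qquad\sum\frac{(W')^2}{W}\lesssim J_\rho+J_r,\qquad\sum|W''|\lesssim L(J_\rho+J_r).
$$
\end{itemize}
\end{lemma}

\pf (i) The inequality $e^{2\phi_i}=K_{ii}\le e^{-\phi_i/L}$ gives $\phi_i\le0$. Then $1\le s_i\le ne^{\phi_i}$, so $\phi_i\ge-\ln n$ and $s_i\le e$. Since $P_r\le K$ and $K$ is symmetric, the first two claims follow. The third follows from the triangle inequality and the formula
\begin{equation}\label{gibbs}
P_r(i,j)=\frac{e^{\phi_j-D_{ij}/r}}{\sum_le^{\phi_l-D_{il}/r}} .
\end{equation}

(ii) Differentiate the objective along its minimizer and use (\ref{foc}). This gives $F_r'=-\frac1{2r}\sum K_{ij}D_{ij}'$ and $F_r''=J_r$. By (\ref{tau}), $\sum K_{ij}|D_{ij}'|\le2e\tau$. At the scale $r=1$ we have $K_{ij}\ge1/(en^2)$ and $D_{ij}'=\phi_i'+\phi_j'-\lambda_{ij}'$. Hence $(D_{ij}')^2\lesssim n^2J_1\le n^2J$.

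(iii) Let $(\mathcal Ah)_i=(1+\frac1L)s_ih_i+\sum_jK_{ij}h_j$. By the symmetry of $K$, $\|\mathcal Ah\|_1\ge\frac1L\sum_is_i|h_i|$. Differentiating (\ref{foc}) once and twice, we get
$$
(\mathcal A\phi')_i=\frac1r\sum_jK_{ij}D_{ij}',\qquad
(\mathcal A\phi'')_i=\frac{s_i(\phi_i')^2}{L^2}-\sum_jK_{ij}(\lambda_{ij}')^2 .
$$
Therefore $\sum s_i|\phi_i'|\lesssim L\tau/r$ and $\sum s_i|\phi_i''|\le2LJ_r$. The function $\pi_{ij}=\ln P_r(i,j)=\lambda_{ij}+\phi_i/L$ thus satisfies
$$
\sum_{i,j}P_r|\pi'|\lesssim\frac{L\tau}r,\qquad\sum_{i,j}P_r(\pi')^2\lesssim J_r,\qquad\sum_{i,j}P_r|\pi''|\lesssim LJ_r .
$$
Now $\ln W$ is the sum of two such functions, $W'=W(\ln W)'$, and $W''=W\big[((\ln W)')^2+(\ln W)''\big]$. Since the rows of $P_\rho$ and $P_r$ sum to $1$, the claims follow. \epf

Call a pair $(i,k)$ {\it near at scale} $\rho$ if $D_{ik}\le\Lambda\rho$. For every other pair, $P_\rho(i,k)\le n^{-14}$. Define the quadratic form
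$$
\cE(v)=\|v\|_2^2+\sum_\rho\frac1\rho\sum_{D_{ik}\le\Lambda\rho}P_\rho(i,k)(v_i-v_k)^2 .
$$
With $\Delta_{ikj}=D_{ij}-D_{kj}$, define also
$$
U_{\rho,r}=\frac1\rho\sum_{i,k,j}W_{\rho,r}(i,k,j)(\Delta_{ikj}')^2,\qquad U=\sum_{\rho\le r}U_{\rho,r}.
$$
All the second derivatives met below will be bounded by $J$, $\cE(m')$ and $U$. The first of these is the second derivative of $\sum_rrF_r$. The next lemma deals with the other two.

\begin{lemma}\label{comp}
There are smooth functions $\Phi_1,\Phi_2$ on $\cP$ such that, along every segment,
\begin{align*}
\Phi_1''&\le-\tfrac14\cE(m')+CL^3J,&|\Phi_1'|&\lesssim L^4\tau,\\
\Phi_2''&\le-\tfrac14U+CL^4J,&|\Phi_2'|&\lesssim L^5\tau .
\end{align*}
\end{lemma}

\pf Fix $\rho\le r$, write $W=W_{\rho,r}$ and $z=\Delta/(\Lambda\rho)$, and put
$$
\Xi_{\rho,r}=\rho\Lambda^2\sum_{i,k,j}W\cos z .
$$
We have $|\Delta_{ikj}'|\le\tau_i+\tau_k+2\tau_j$, and each marginal of $W$ is bounded by $e$. With Lemma \ref{kernel}(iii), this gives $|\Xi_{\rho,r}'|\lesssim L^3\tau$. Next,
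$$
\Xi_{\rho,r}''=\rho\Lambda^2\sum\big(W''\cos z-2W'z'\sin z-W(z')^2\cos z\big),
$$
and $2|W'z'|\le\frac14W(z')^2+4(W')^2/W$. Since $|\Delta_{ikj}|\le D_{ik}$, we have $\cos z\ge\frac12$ when $(i,k)$ is near at scale $\rho$. It follows that
$$
\Xi_{\rho,r}''\le-\frac14U_{\rho,r}+CL^3(\rho J_\rho+rJ_r)+\frac{3}{2\rho}\sum_{D_{ik}>\Lambda\rho}\sum_jW(\Delta')^2 .
$$
By Lemma \ref{kernel}(ii), the last term is at most $Cn\cdot n^2\cdot n^{-14}\cdot n^2J$. There are at most $n^2$ pairs of scales. Hence $\Phi_2=\sum_{\rho\le r}\Xi_{\rho,r}$ has the required properties.

The same computation applies with $m_i-m_k=D_{i\bot}-D_{k\bot}$ in place of $\Delta_{ikj}$. Call the resulting functions $\tilde\Xi_{\rho,r}$, and take $\Phi_1=\sum_\rho\tilde\Xi_{\rho,\rho}-\|m\|_2^2$. \epf

\subsection{The matrix $G$}

Put $\bar r=\min(2r,1)$. For $\sigma=(j,l)\in I^2$, let
$$
Q_r(i,\sigma)=W_{r,\bar r}(i,j,l),\qquad M_r(\sigma)=\sum_iQ_r(i,\sigma).
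$$
Thus $Q_r$ is a Markov kernel from $I$ to $I^2$, and by Lemma \ref{kernel}(i),
\begin{equation}\label{ratio}
e^{-4D_{ik}/r}\le Q_r(k,\sigma)/Q_r(i,\sigma)\le e^{4D_{ik}/r}.
\end{equation}
Define
$$
G_r(i,k)=\sum_\sigma\frac{Q_r(i,\sigma)Q_r(k,\sigma)}{M_r(\sigma)},\qquad G=\eta\,{\rm Id}+\sum_rrG_r .
$$
The matrix $G$ is symmetric, positive definite and smooth in $p$.

\begin{lemma}\label{matrix}
(i) If $\|g\|_\infty\le1$, then $m+\delta Gg$ is safe for $p$.

(ii) For every $v\in\R^I$, $\ v\cdot G^{-1}v\lesssim\cE(v)$.
\end{lemma}

\pf (i) We have $G_rg=Q_r\bar g_r$, where
\begin{equation}\label{gbar}
\bar g_r(\sigma)=\frac1{M_r(\sigma)}\sum_iQ_r(i,\sigma)g_i\in[-1,1].
\end{equation}
By (\ref{ratio}), $\|Q_r(i,\cdot)-Q_r(k,\cdot)\|_1\le2(1-e^{-4D_{ik}/r})\le8D_{ik}/r$. So $v=\delta\sum_rrG_rg$ satisfies $|v_i-v_k|\le8(L+1)\delta D_{ik}=\beta D_{ik}$ and $\|v\|_\infty\le2\delta\le\beta$. Apply Proposition \ref{safe} with $w=\delta\eta g$.

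(ii) Put $h_1(j,l)=v_j$, and $h_r(j,l)=v_j-v_l$ for $r<1$. Then $Q_1h_1=P_1v$, and $Q_rh_r=P_rv-P_{2r}v$ for $r<1$. Hence $v=(v-P_\eta v)+\sum_rQ_rh_r$. By the Cauchy--Schwarz inequality, for every $g$,
$$
(g\cdot v)^2\le(g\cdot Gg)\Big(\frac1\eta\|v-P_\eta v\|_2^2+\sum_r\frac1r\sum_\sigma M_r(\sigma)h_r(\sigma)^2\Big).
$$
Take $g=G^{-1}v$. Use $(v_j-v_l)^2\le2(v_i-v_j)^2+2(v_i-v_l)^2$, Jensen's inequality and the bound on column sums. We obtain
$$
v\cdot G^{-1}v\lesssim\|v\|_2^2+\sum_\rho\frac1\rho\sum_{i,k}P_\rho(i,k)(v_i-v_k)^2 .
$$
The pairs that are not near contribute at most $Cn^{-12}\|v\|_2^2$. \epf

\begin{lemma}\label{deriv}
Let $g$ be a fixed vector with $\|g\|_\infty\le1$. Then
$$
|g\cdot G'g|\lesssim L^2\tau,\qquad-g\cdot G''g\lesssim LJ,\qquad\cE(G'g)\lesssim L^2J+LU .
$$
\end{lemma}

\pf Fix $r$ and write $Q,M,\bar g$ for $Q_r,M_r,\bar g_r$. We have
$$
g\cdot G_rg=\max_{h}\sum_{i,\sigma}Q(i,\sigma)\big(2g_ih(\sigma)-h(\sigma)^2\big),
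$$
and the maximum is attained at $h=\bar g$. Freezing $h$ at its current optimal value gives a smooth function of $t$ that touches $g\cdot G_rg$ from below. Therefore $|g\cdot G_r'g|\le3\sum|Q'|$ and $-g\cdot G_r''g\le3\sum|Q''|$. Multiply by $r$, sum over $r$, and use Lemma \ref{kernel}(iii). This proves the first two estimates.

For the third, put $v=G_r'g$ and $\chi=Q'/Q$. Differentiating $G_rg=Q\bar g$ and (\ref{gbar}), we get
$$
v_i=\sum_\sigma Q(i,\sigma)\big(\chi(i,\sigma)\bar g(\sigma)+\bar g'(\sigma)\big),\qquad
\bar g'(\sigma)=\sum_i\frac{Q(i,\sigma)}{M(\sigma)}\chi(i,\sigma)\big(g_i-\bar g(\sigma)\big).
$$
Let $\mu_i=\sum_\sigma Q(i,\sigma)\big(|\chi(i,\sigma)|+|\bar g'(\sigma)|\big)$. Then $|v_i|\le\mu_i$, and by Jensen's inequality
\begin{equation}\label{mu}
\|\mu\|_2^2\lesssim\sum Q\chi^2\lesssim J_r+J_{\bar r}.
\end{equation}
We estimate $\cE(rv)$ scale by scale. A scale $\rho$ contributes at most $Cr^2\|\mu\|_2^2/\rho$. So the term $\|rv\|_2^2$ and the scales $\rho\ge r/\Lambda$ together contribute at most $C\Lambda r\|\mu\|_2^2$.

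Now let $\rho<r/\Lambda$ and let $(i,k)$ be near at scale $\rho$. Then $D_{ik}\le\Lambda\rho<r$, and (\ref{ratio}) gives
\begin{equation}\label{close}
|Q(k,\sigma)-Q(i,\sigma)|\lesssim\frac{\Lambda\rho}{r}\,Q(i,\sigma).
\end{equation}
By (\ref{gibbs}), for $\sigma=(j,l)$,
$$
\chi(k,\sigma)=\chi(i,\sigma)+\zeta(\sigma)+\nu,\qquad\zeta(\sigma)=\frac{\Delta_{ikj}'}{r}+\frac{\Delta_{ikl}'}{\bar r},
$$
where $\nu$ does not depend on $\sigma$. The rows of $Q\chi=Q'$ sum to $0$. Hence
$$
\nu=-\sum_\sigma\big(Q(k,\sigma)-Q(i,\sigma)\big)\chi(i,\sigma)-\sum_\sigma Q(k,\sigma)\zeta(\sigma).
$$
Moreover
$$
v_k-v_i=\sum_\sigma\big(Q(k,\sigma)-Q(i,\sigma)\big)\big(\chi(i,\sigma)\bar g(\sigma)+\bar g'(\sigma)\big)+\sum_\sigma Q(k,\sigma)\big(\zeta(\sigma)+\nu\big)\bar g(\sigma).
$$
These two identities and (\ref{close}) yield
$$
|v_k-v_i|\lesssim\frac{\Lambda\rho}{r}\,\mu_i+\sum_\sigma Q(i,\sigma)|\zeta(\sigma)| .
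$$
Square this inequality, multiply by $r^2P_\rho(i,k)/\rho$ and sum over the near pairs. By Jensen's inequality, the scale $\rho$ contributes to $\cE(rv)$ at most
$$
C\big(\Lambda^2\rho\|\mu\|_2^2+U_{\rho,r}+U_{\rho,\bar r}\big).
$$
The scales $\rho<r/\Lambda$ add up to at most $2r/\Lambda$. With (\ref{mu}) we conclude that
$$
\cE(rG_r'g)\lesssim Lr(J_r+J_{\bar r})+\sum_{\rho\le r}(U_{\rho,r}+U_{\rho,\bar r}).
$$
Since $\cE(G'g)\le(L+1)\sum_r\cE(rG_r'g)$, the third estimate follows. \epf

\subsection{Construction of $B$}

\begin{theorem}\label{exist}
There are continuous maps $B$ and $\Gamma$ that satisfy (B1)--(B3) with $A\lesssim\varepsilon^{-1}\log^7n$. They also satisfy:
\begin{itemize}
\item[(B4)] $B(y,\cdot)$ is continuously differentiable, and its derivative at $p$ equals that of $B(\Gamma(y,p),\cdot)$ at $p$.
\end{itemize}
\end{theorem}

\pf For absolute constants $C_1,C_2$ to be chosen, put
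$$
\Phi=C_1\big(\delta^{-1}\Phi_1+\delta L\Phi_2\big)-C_2\,\delta^{-1}L^3\sum_rrF_r
$$
and
\begin{equation}\label{bell}
B(y,p)=\Phi(p)+\max_{\|g\|_\infty\le1}\Big(g\cdot(y-m)-\frac\delta2\,g\cdot Gg\Big).
\end{equation}
The maximizer $g^*=g^*(y,p)$ is unique and continuous. Define $\Gamma(y,p)=m+\delta Gg^*$. We also use the unconstrained maximum
$$
H(y,p)=\frac1{2\delta}(y-m)\cdot G^{-1}(y-m).
$$

\noindent{\bf Step 1}. {\it Properties (B2)--(B4).} The choice $g=0$ gives $B(y,p)\ge\Phi(p)=B(m,p)$, which is (B3). The vector $y^*=\Gamma(y,p)$ is safe by Lemma \ref{matrix}(i). The gradient in $g$ of the bracket in (\ref{bell}), taken at $g^*$, is $y-y^*$. Optimality on the cube therefore means that $g^*\cdot(y-y^*)=\|y-y^*\|_1$. When $y$ is replaced by $y^*$, the same $g^*$ is the unconstrained maximizer. Hence
$$
B(y^*,p)=\Phi(p)+H(y^*,p),\qquad B(y,p)=\|y-y^*\|_1+B(y^*,p).
$$
This is (B2). Since the maximizer is unique, the envelope theorem gives
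\begin{equation}\label{env}
B'=\Phi'-g^*\cdot m'-\frac\delta2\,g^*\cdot G'g^* .
\end{equation}
As $g^*(y,p)=g^*(y^*,p)$, (B4) follows.

\medskip\noindent
{\bf Step 2}. {\it Concavity.} Fix $y$ and a point $p$ in the interior of the segment, and let $g^*,y^*$ be as above. For every $\tilde p\in\cP$,
\begin{equation}\label{touch}
B(y,\tilde p)\le\|y-y^*\|_1+\Phi(\tilde p)+H(y^*,\tilde p),
\end{equation}
with equality at $\tilde p=p$. Differentiating $H(y^*,\cdot)$ twice at $p$, we find
$$
H''=\frac1\delta\,(m'+\delta G'g^*)\cdot G^{-1}(m'+\delta G'g^*)-\frac\delta2\,g^*\cdot G''g^* .
$$
By Lemmas \ref{matrix}(ii) and \ref{deriv},
$$
H''\le C\big(\delta^{-1}\cE(m')+\delta LU+\delta L^2J\big).
$$
By Lemmas \ref{kernel}(ii) and \ref{comp},
$$
\Phi''\le-\frac{C_1}4\big(\delta^{-1}\cE(m')+\delta LU\big)+\Big(CC_1(\delta^{-1}L^3+\delta L^5)-C_2\delta^{-1}L^3\Big)J .
$$
Recall that $\delta L\le1$. If we choose first $C_1$ and then $C_2$ large enough, we get $\Phi''+H''\le0$ at $p$.

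Let $b(t)$ be the restriction of $B(y,\cdot)$ to the segment. We have shown that at each interior point $b$ is touched from above by a smooth function whose second derivative at that point is nonpositive. Suppose that $b$ falls below its chord $b_0$. Then, for small $\nu>0$, the function $b(t)-b_0(t)+\nu t(1-t)$ has an interior minimum. This point remains a minimum when $b$ is replaced by its touching function, although the second derivative there is at most $-2\nu$. This is a contradiction. The segment was arbitrary, so $B(y,\cdot)$ is concave.

\medskip\noindent
{\bf Step 3}. {\it The Lipschitz bound.} By (\ref{env}), (\ref{tau}) and Lemmas \ref{kernel}, \ref{comp} and \ref{deriv},
$$
|B'|\lesssim\big(\delta^{-1}L^4+\delta L^6+1+\delta L^2\big)\tau\lesssim\delta^{-1}L^4\tau .
$$
Since $\delta^{-1}\lesssim L^3/\varepsilon$, integration along the segment completes the proof of (B1). \epf

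\noindent{\it Proof of Theorem \ref{main}}. Apply Theorems \ref{verif} and \ref{exist} with $\varepsilon/6$ in place of $\varepsilon$, and note that $\Pi$ is nonincreasing. For the last assertion take $\varepsilon=1$. Then use $Y_0\le\Pi(1)$ and $\bar Y-\Pi(\alpha)\le\alpha(\bar Y-\Pi(1))$ for $\alpha\ge1$. \epf

\begin{remark}\rm
On a grid with $K$ dates, the prophet minimizes a submodular function of $NK$ binary variables. This can be done in polynomial time (Gr\"otschel, Lov\'asz and Schrijver (1981)), so the bounds (\ref{intro}) can be simulated without listing the modes. The feedback $\Gamma$ depends on $p$ only through the $n\times n$ matrix $D$.
\end{remark}

\section{Connection with online optimization}

The strategy of Section 3 uses the law of the payoffs. We now dispense with it. Nonnegative submodular functions $f_1,f_2,\dots$ on $\cJ$ are fixed in advance and revealed one at a time. After seeing $f_k$, the manager chooses a mode $Z_k$ and pays $\ell(Z_{k-1},Z_k)+f_k(Z_k)$, where $Z_0=S_0$. Let ${\rm OPT}_K$ be the least cost of the first $K$ steps with hindsight.

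\begin{theorem}\label{online}
There is a randomized online algorithm such that, for every sequence $(f_k)$ and every $K$,
$$
E\sum_{k=1}^Kf_k(Z_k)\le20\,{\rm OPT}_K,\qquad E\sum_{k=1}^K\ell(Z_{k-1},Z_k)\lesssim(\log n)^7\,{\rm OPT}_K .
$$
\end{theorem}

For the Hamming distance, $a_i=b_i=1$, the competitive ratio is thus $O(\log^7N)$.

\medskip
\pf Take $B,\Gamma,A$ from Theorem \ref{exist} and $Z$ from Proposition \ref{round}, with $\varepsilon=1/4$. We use the work function of Borodin, Linial and Saks (1992), defined on $\cJ$ by
$$
w_0(x)=\|x-x_0\|_1,\qquad w_k(x)=\min_{\tilde x\in\cJ}\big(w_{k-1}(\tilde x)+f_k(\tilde x)+\|\tilde x-x\|_1\big).
$$
By induction $w_k\ge w_0$. By (\ref{sym}) and (\ref{code}), $\min w_K\le4\,{\rm OPT}_K$. The algorithm starts from $y_0=x_0$ and, at step $k$, chooses
$$
p_k\in\operatorname*{argmax}_{p\in\cP}\big(B(y_{k-1},p)-A\la p,w_{k-1}+f_k\ra\big),\qquad y_k=\Gamma(y_{k-1},p_k),\qquad Z_k=Z(y_k).
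$$
Put $\Psi_k=\max_p\big(B(y_k,p)-A\la p,w_k\ra\big)$. Given $p$, move each $x$ to a minimizer $\tilde x$ in the definition of $w_k(x)$. The Lipschitz bound in (B1) then shows that
$$
\Psi_k\le\max_p\big(B(y_k,p)-A\la p,w_{k-1}+f_k\ra\big).
$$
By (B4), $p_k$ satisfies the first order condition of this concave problem, so it is a maximizer. Using (B2), we obtain
$$
\Psi_k\le B(y_k,p_k)-A\la p_k,w_{k-1}+f_k\ra\le\Psi_{k-1}-\|y_k-y_{k-1}\|_1-A\la p_k,f_k\ra .
$$
Let $p_0$ be the point mass at $x_0$. By (B1), $\Psi_0=B(x_0,p_0)$. Testing $\Psi_K$ with the point mass at $x$, and using (B1) and (B3),
$$
\Psi_K\ge B(x_0,p_0)-Aw_0(x)-Aw_K(x)\ge\Psi_0-2Aw_K(x).
$$
Summation over $k$ therefore gives
$$
\sum_{k=1}^K\big(\|y_k-y_{k-1}\|_1+A\la p_k,f_k\ra\big)\le2A\min w_K\le8A\,{\rm OPT}_K .
$$
The vectors $y_k$ are deterministic and $y_k$ is safe for $p_k$. Proposition \ref{round} concludes the proof. \epf

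\begin{remark}\rm
Theorems \ref{main} and \ref{online} remain true when the modes are restricted to a family $\mathcal L\subset\cJ$ that contains $\emptyset,V,S_0$ and is closed under union and intersection. This covers precedence constraints and units with several ordered levels. Indeed, let $\bar S$ be the smallest member of $\mathcal L$ containing $S$. Let $f\ge0$ be submodular on $\mathcal L$ and let $M\ge\max f$. Then $f+M|\cdot|$ is nondecreasing and submodular on $\mathcal L$. Hence $f(\bar S)+M(|\bar S|-|S|)$ is a nonnegative submodular extension of $f$ to $\cJ$. Run the proofs with laws $p$ carried by $\mathcal L$. Proposition \ref{round}(iii), applied to $|\bar S|-|S|$, shows that the chosen modes lie in $\mathcal L$ almost surely.
\end{remark}

\section{Lower bounds}

We first show that Theorem \ref{main} fails when the units are substitutes, even in a Brownian filtration. In this section $a_i=b_i=1$ and $S_0=\emptyset$.

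\begin{proposition}
For large $N$ there are a horizon $T$ and bounded submodular payoff rates, progressively measurable in a Brownian filtration, such that
$$
\bar Y-Y_0\ge\frac{N\lfloor N/4\rfloor}{32}\qquad\mbox{and}\qquad\bar Y-\Pi(\alpha)\le\frac{\alpha N}2\quad\mbox{for all }\alpha>0 .
$$
For these payoffs, (\ref{intro}) requires $\alpha$ to be at least of order $N$.
\end{proposition}

\pf Put $K=\lfloor N/4\rfloor$. At least $2^N/(N+1)$ sets have size $\lfloor N/2\rfloor$, and a Hamming ball of radius $N/8$ has at most $2^{0.55N}$ elements. A greedy choice gives a family $\cC_0$ of $2^K$ such sets at mutual distance at least $N/8$. Label them by $\{-1,1\}^K$. Let $\xi_k$ be the sign of the Brownian increment over $[2k-1,2k]$. Let $\cC_k$ consist of the sets whose label begins with $\xi_1,\dots,\xi_k$. Take $T=2K+1$, and put
$$
\psi_t(S)=-N\Big(\ind_{\{S\notin\cC_k\}}+\big(|S|-\lfloor N/2\rfloor\big)^2\Big),\qquad t\in[2k,2k+1),\quad0\le k\le K,
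$$
and $\psi_t=0$ at other times. The mixed second differences of the square equal $2$, and those of the indicator are at least $-2$. So $\psi_t$ is submodular. Clearly $\bar Y=0$. The prophet can move at once to the only member of $\cC_K$, which proves the second inequality.

Consider a strategy and fix $k<K$. If it avoids $\cC_k$ during $[2k,2k+1)$, it loses at least $N$ there. Otherwise let $S$ be the first member of $\cC_k$ that it occupies in this interval. Given $\cF_{2k+1}$, we have $S\notin\cC_{k+1}$ with probability $1/2$. In that case the strategy either loses at least $N$ during $[2k+2,2k+3)$ or pays at least $N/8$ to reach $\cC_{k+1}$. Its expected loss on $[2k,2k+3)$ is therefore at least $N/16$. No time belongs to more than two of these $K$ intervals, and the first inequality follows. \epf

Under complementarity, some power of $\log N$ is still unavoidable in Theorem \ref{online}.

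\begin{proposition}
Every randomized online algorithm for the problem of Section 6 has competitive ratio at least $c\log N$, where $c>0$ is absolute.
\end{proposition}

\pf Bubeck, Coester and Rabani (2023) prove that, on every metric space with $k$ points and with arbitrary nonnegative running costs, the randomized competitive ratio is at least $c\log k$. We apply this to the points $0,1,\dots,N$ of the line. Infinite costs may be replaced by $2N$, which is enough to pay for a round trip. Given a cost $h\ge0$ on these points, put
$$
f(S)=h(0)+\sum_{i\in S}\big(h(i)-h(i-1)\big)+M\,\#\{i<j:\ i\notin S,\ j\in S\}.
$$
This function is submodular and $f(\{1,\dots,k\})=h(k)$. For large $M$ it satisfies $f(S)\ge h(|S|)$ for all $S$. An online algorithm on $\cJ$ thus yields, through $S\mapsto|S|$, an algorithm on the line with no larger cost. The hindsight optimum on $\cJ$ is at most that on the line, and the claim follows. \epf

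\begin{remark}\rm
The best exponent of $\log N$ in Theorem \ref{online} lies between $1$ and $7$, and we have not determined it. We do not know whether $n$ can be replaced by $N$ when the start-up costs are of widely different sizes. The algorithm of Section 6 optimizes over $\cP$, and we do not claim that it runs in polynomial time.
\end{remark}

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
\item Borodin, A., Linial, N. and Saks, M. (1992). An optimal on-line algorithm for metrical task system. {\it J. ACM} 39, 745--763.
\item Brennan, M. J. and Schwartz, E. S. (1985). Evaluating natural resource investments. {\it J. Business} 58, 135--157.
\item Brown, D. B., Smith, J. E. and Sun, P. (2010). Information relaxations and duality in stochastic dynamic programs. {\it Oper. Res.} 58, 785--801.
\item Bubeck, S., Coester, C. and Rabani, Y. (2023). The randomized $k$-server conjecture is false! {\it Proc. STOC}. arXiv:2211.05753.
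\item Bubeck, S., Cohen, M. B., Lee, J. R. and Lee, Y. T. (2019). Metrical task systems on trees via mirror descent and unfair gluing. {\it Proc. SODA}. arXiv:1807.04404.
\item Buchbinder, N., Naor, J. and Wajc, D. (2025). Chasing submodular objectives, and submodular maximization via cutting planes. arXiv:2511.13605.
\item Carmona, R. and Ludkovski, M. (2008). Pricing asset scheduling flexibility using optimal switching. {\it Appl. Math. Finance} 15, 405--447.
\item Chizat, L., Peyr\'e, G., Schmitzer, B. and Vialard, F.-X. (2018). Scaling algorithms for unbalanced optimal transport problems. {\it Math. Comp.} 87, 2563--2609.
\item Coester, C. and Lee, J. R. (2019). Pure entropic regularization for metrical task systems. arXiv:1906.04270.
\item Cosson, R. and Massouli\'e, L. (2024). Barely random algorithms and collective metrical task systems. arXiv:2403.11267.
\item Djehiche, B., Hamad\`ene, S. and Popier, A. (2009). A finite horizon optimal multiple switching problem. {\it SIAM J. Control Optim.} 48, 2751--2770. arXiv:0707.2663.
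\item Gr\"otschel, M., Lov\'asz, L. and Schrijver, A. (1981). The ellipsoid method and its consequences in combinatorial optimization. {\it Combinatorica} 1, 169--197.
\item Hamad\`ene, S. and Zhang, J. (2010). Switching problem and related system of reflected backward SDEs. {\it Stochastic Process. Appl.} 120, 403--426.
\item Hazan, E. and Kale, S. (2012). Online submodular minimization. {\it J. Mach. Learn. Res.} 13, 2903--2922.
\item Hu, Y. and Tang, S. (2010). Multi-dimensional BSDE with oblique reflection and optimal switching. {\it Probab. Theory Related Fields} 147, 89--121.
\item Kesselheim, T., Molinaro, M., Patton, K. and Singla, S. (2026). Online algorithms via minimax and posterior matching. arXiv:2608.01616.
\item Krengel, U. and Sucheston, L. (1978). On semiamarts, amarts, and processes with finite value. In {\it Probability on Banach Spaces}, Dekker, 197--266.
\item Lee, J. R. and Naor, A. (2005). Extending Lipschitz functions via random metric partitions. {\it Invent. Math.} 160, 59--95.
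\item Lov\'asz, L. (1983). Submodular functions and convexity. In {\it Mathematical Programming: The State of the Art}, Springer, 235--257.
\item OpenAI (2026). Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math.
\item Razborov, A. A. (1992). On submodular complexity measures. In {\it Boolean Function Complexity}, London Math. Soc. Lecture Note Ser. 169, 76--83.
\item Sellke, M. (2020). Chasing convex bodies optimally. {\it Proc. SODA}. arXiv:1905.11968.
\item Topkis, D. M. (1998). {\it Supermodularity and Complementarity}. Princeton University Press.
\end{list}}

\end{document}
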